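\documentclass[final]{siamltex}
\usepackage{amssymb,amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}

\title{Optimal computation of roots of polynomials: matching upper and lower bounds on the multiplicative complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many multiplications, divisions, and comparisons are needed to compute all roots of a complex polynomial of degree $n$ with normwise backward error $2^{-b}$. The model is the standard one of algebraic complexity: arithmetic is exact and linear operations are not counted. Algorithms may be randomized but must always be correct. The answer is $\Theta(n\log b)$ throughout the range $\log^2 n\le b\le n^{O(1)}$. The lower bound appears to be the first one for root finding that is superlinear in the degree. The upper bound comes from a new algorithm that works with rational functions of the companion matrix. If all operations are counted, it needs $O(n\log n\,\log(nb))$ of them on every input, in expectation. For $b=n^{O(1)}$ this improves Pan's bound $O(n\log^4 n)$ to $O(n\log^2 n)$, the cost of multiplying out $n$ linear factors.
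\end{abstract}

\begin{keywords}
polynomial, root, companion matrix, backward error, algebraic complexity, lower bound, matrix sign function, continued fraction
\end{keywords}

\begin{AMS}
65H04, 68Q17, 68W30, 65F15
\end{AMS}

\section{Introduction}

Suppose we are given the coefficients of a complex polynomial
$p(z)=a_nz^n+\cdots+a_1z+a_0$ and an integer $b\ge2$. We want numbers $\hat z_1,\dots,\hat z_n$ such that
\begin{equation}\label{eq:be}
\Bigl\lVert p-\gamma\prod_{i=1}^n(z-\hat z_i)\Bigr\rVert\le 2^{-b}\norm{p}
\quad\text{for some }\gamma\in\C .
\end{equation}
Here and below $\norm{\cdot}$ is the $1$-norm of the coefficient vector, and logarithms are to base $2$. Up to the choice of norm, this is the optimally scaled backward error studied by Aurentz, Mach, Robol, Vandebril, and Watkins \cite{AMRVW}. Their companion QR and QZ algorithms need $O(n^2)$ operations, provided that $O(n)$ iterations suffice. It is natural to ask how many operations the problem itself requires.

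This has been open from both sides. The best upper bound, due to Pan \cite{Pan}, is $O(n\log^2n\,(\log^2n+\log b))$ for $b\ge n\log n$. The known lower bounds are the obvious $\Omega(n)$ and Renegar's $\Omega(\log b)$ \cite{Ren}. By contrast, the inverse problem, that of computing the coefficients from the roots, was settled by Strassen in 1973 \cite{Str73}. It takes $\Theta(n\log n)$ \emph{essential} operations, that is, operations other than additions and multiplications by constants.

In this paper we settle root finding in the same sense. Let $L(n,b)$ be the least expected number of essential operations, on the worst input, of a randomized algorithm whose output always satisfies (\ref{eq:be}). We prove that
\begin{equation}\label{eq:main}
L(n,b)=\Theta(n\log b)\qquad\text{for }\ \log^2n\le b\le n^{O(1)}.
\end{equation}
In particular, when $b$ grows like a power of $n$, finding the roots is exactly as hard as multiplying them out, up to a constant factor. This is the main message of the paper.

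The paper is organized as follows. Section~\ref{sec:earlier} reviews earlier work, and Section~\ref{sec:tools} describes the model and the basic operations. The algorithm is presented in Section~\ref{sec:alg}. For all $n$ and $b$ it uses $O(n\log(nb))$ essential operations and $O(n\log n\log(nb))$ operations in total (Theorem~\ref{thm:upper}). A variant needs only $O(n\log b)$ essential operations when $b\ge\log n$ (Theorem~\ref{thm:low}). No assumption is made on the condition or the separation of the roots. Section~\ref{sec:lower} contains the lower bound (Theorem~\ref{thm:lower}), which also covers deterministic algorithms, and the corresponding results for the forward error.

The algorithm rests on one observation. If the roots are divided into two classes by the sign of $\re(\theta p'(z_i))$, with a random $\theta$, then \emph{every cluster of roots, at every scale, meets both classes}. We find the smaller class recursively. Its members then serve as landmarks from which the larger class is found directly. There is only one recursive call, of at most half the size, so the whole computation costs no more than a constant times its first level.

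These are results about exact arithmetic. The intermediate quantities have an enormous dynamic range, and we make no claim about the behavior of the algorithm in floating point.

\section{Earlier work}\label{sec:earlier}

For companion matrix methods we refer to \cite{AMVW,AMRVW}. The nearly linear algorithms descend from Sch\"onhage's splitting circle method \cite{Sch82}. Neff and Reif \cite{NR} obtained $O(n\log^5n\log b)$ operations and Pan \cite{Pan} the bound quoted above.\footnote{Feng and Nir \cite{FN} report that they could not verify parts of the running time analysis in \cite{Pan}. We do not use that analysis.} These algorithms are deterministic and keep the working precision under control; ours does neither. They locate large clusters by means of the zeros of a high derivative, split $p$ into balanced factors, and recurse on all of the factors. Our use of a smaller auxiliary polynomial is in the same spirit, but ours locates all clusters at once.

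Several ingredients are old. Splitting a polynomial by a sign iteration modulo $p$ is due to Cardinal \cite{Car}; see also \cite{BP}. We scale the iteration much as Byers and Xu do \cite{BX}. Reading roots from a continued fraction is the idea of Rutishauser's qd algorithm \cite{Rut}. Repeated squaring finds all roots at once when their moduli are well separated, as in Graeffe's method \cite{MZ}. The difficulty, which we overcome, is to arrange such a separation cheaply for every input. Random perturbation of the input is a familiar device \cite{BGKS}. For low precision we use the piecewise Taylor approximation of Moroz \cite{Mor}, whose bound for root isolation depends on the condition number.

Renegar's lower bound does not grow with $n$, and the topological bounds initiated by Smale \cite{Sma} are at most linear in $n$. Strassen's degree bound \cite{Str73} applies to rational functions that are computed exactly. The roots are not rational functions of the coefficients, and an algorithm may return any approximation to them. We bridge this gap by a dimension count, as in Sch\"onhage's proof of the degree bound \cite{Sch76}, together with a Remez inequality and Ben-Or's count of connected components \cite{BO}.

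\section{The model and the basic operations}\label{sec:tools}

\subsection{Counting operations}

An algorithm is a computation tree over $\R$ with operations $+,-,\times,/$, two-way comparisons, and arbitrary constants. Complex numbers are pairs of reals. An operation is \emph{essential} if it is a comparison, a division by a quantity that depends on the input, or a product of two such quantities. This is Ostrowski's measure \cite{BCS}. Random choices are made independently of the input and are treated as constants. The output must be correct for every outcome of these choices.

When we count \emph{all} operations, we assume as usual that the roots of unity for the FFT are available. Drawing a uniform point from the unit circle or the unit disk counts as one operation.

We use the following standard bounds for polynomials of degree $O(m)$; see \cite[Chaps.~2, 3]{BCS} and \cite{Bre,Str83}.
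\begin{enumerate}
\item[(F1)] Multiplication, division with remainder, and the reciprocal or exponential of a power series to $O(m)$ terms take $O(m)$ essential operations.
\item[(F2)] Multiplying out $m$ linear factors, adding $m$ simple fractions, evaluating at $m$ points, inverting modulo a polynomial, and finding all quotients of the Euclidean algorithm take $O(m\log m)$ essential operations.
\end{enumerate}
In each case the total number of operations is larger by a factor $O(\log m)$.

\subsection{Functions of the companion matrix}

Let $p$ be monic with simple zeros $z_1,\dots,z_m$. The polynomials in its companion matrix form the algebra $\C[z]/(p)$. An element $y$ of this algebra is determined by its \emph{values} $y_i=y(z_i)$, and each arithmetic operation acts on all values simultaneously. We store elements as fractions and perform a single inversion at the end. Then $s$ operations in the algebra cost $O(sm+m\log m)$ essential operations. We also have
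\begin{equation}\label{eq:pf}
\frac{yp'\bmod p}{p}=\sum_{i=1}^m\frac{y_i}{z-z_i}.
\end{equation}

The next lemma roughly halves the logarithmic range of the values.

\begin{lemma}\label{lem:comp}
Let $K,\lambda\ge1$. Suppose that $(K\lambda^2)^{-1}\le|y|\le K\lambda^2$ and $|\re y|\ge|y|/K$. Then $y^+=(y+1/y)/(2\lambda)$ satisfies $(K\lambda)^{-1}\le|y^+|\le K\lambda$ and $|\re y^+|\ge|y^+|/K$. The real parts of $y$ and $y^+$ have the same sign.
\end{lemma}

\begin{proof}
Write $y=re^{i\psi}$. Then $|y+1/y|\le r+1/r\le2K\lambda^2$. Moreover, $\re(y+1/y)=(r+1/r)\cos\psi$, whose modulus is at least $\max\{2,|y+1/y|\}/K$.
\end{proof}

The roots will eventually be read off from the Euclidean algorithm.

\begin{lemma}\label{lem:cf}
Let $g$ be monic with simple zeros $x_1,\dots,x_r$, and let $h/g=\sum_iW_i/(z-x_i)$. For $S\subseteq\{1,\dots,r\}$ and $1\le k\le r$ put
\[
c_S=\prod_{i\in S}W_i\prod_{i,l\in S,\ i<l}(x_i-x_l)^2,\qquad H_k=\sum_{|S|=k}c_S .
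\]
If all $H_k$ are nonzero, then the Euclidean algorithm on $(g,h)$ has $r$ linear quotients. The zero of the $k$th quotient is $A_k-A_{k-1}$, where $A_0=0$ and
\[
A_k=H_k^{-1}\sum_{|S|=k}c_S\sum_{i\in S}x_i .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $H_k$ is the $k$th Hankel determinant of the moments $\sum_iW_ix_i^j$. By the classical theory of Jacobi continued fractions \cite{Gra}, the quotients are then linear, and the monic denominators $\pi_k$ of the convergents are the orthogonal polynomials for these moments. They satisfy $\pi_k=(z-\alpha_k)\pi_{k-1}-\beta_k\pi_{k-2}$, where $\alpha_k$ is the zero of the $k$th quotient. Heine's formula gives $\pi_k=H_k^{-1}\sum_{|S|=k}c_S\prod_{i\in S}(z-x_i)$. Now compare the coefficients of $z^{k-1}$.
\end{proof}

Finally, a small forward error implies a small backward error.

\begin{lemma}\label{lem:fb}
Let $p=\gamma\ell_1\cdots\ell_n$, where each $\ell_i$ is $z-z_i$ or $1-z_iz$. If each $z_i$ is changed by at most $t$, then $p$ changes by at most $((1+nt)^n-1)\norm p$.
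\end{lemma}

\begin{proof}
Suppose $P$ is a scalar multiple of a product of some of the factors, including $\ell_i$. Carry out the division by $\ell_i$ from the end at which $\ell_i$ has its larger coefficient. Each coefficient of the quotient is then at most $\norm P$ in modulus, so $\norm{P/\ell_i}\le n\norm P$. Expand the perturbed product and apply this bound repeatedly to each term.
\end{proof}

\section{The algorithm}\label{sec:alg}

Fix a power of two $N\ge64$, and put
\[
\sigma=2^{-N},\qquad\tau=2^{-2N},\qquad K=N^3,\qquad s=2\log N,\qquad\lambda_j=2^{2^j}.
\]
We call a monic polynomial of degree at most $N$ \emph{regular} if its zeros lie in $|z|\le1/2$ and are at least $\sigma$ apart. Applying Lemma~\ref{lem:comp} with $\lambda=\lambda_{s-1},\dots,\lambda_0$ takes moduli in $[2^{-N^2},2^{N^2}]$ to moduli in $[1/(2K),2K]$.

The procedures below fail with small probability. If one of them meets a zero divisor or an unexpected degree, it stops and reports failure, so the operation bounds hold in all cases.

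\subsection{Splitting every cluster}

Let $d_i$ denote the distance from $z_i$ to the nearest other zero of $p$. The following lemma is the key to the algorithm.

\begin{lemma}\label{lem:net}
Let $p$ be monic with simple zeros $z_1,\dots,z_m$, $m\ge2$. Let $|\theta|=1$, and suppose that $|\re\theta p'(z_i)|\ge|p'(z_i)|/K$ for all $i$. Then for every $i$ there is an $l$ such that $|z_l-z_i|\le4m^2Kd_i$ and the real parts of $\theta p'(z_i)$ and $\theta p'(z_l)$ have opposite signs.
\end{lemma}

\begin{proof}
Take $i=1$. Put $r_l=|z_l-z_1|$ and $\mu(r)=\prod_{l\ge2}(1-r/r_l)$. Then $\mu(0)=1$ and $|\mu'(0)|\ge1/d_1$. Markov's inequality on $[0,R]$ says that $|\mu'(0)|\le(2m^2/R)\max|\mu|$. Taking $R=4m^2Kd_1$, we find an $r\in(0,R]$ with $|\mu(r)|\ge2K$. On the circle $|z-z_1|=r$,
\[
|p(z)|\ge r\prod_{l\ge2}|r_l-r|=r\,|p'(z_1)|\,|\mu(r)| .
\]
Integrating $1/(\theta p)$ around this circle gives
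\[
\Bigl|\sum_{r_l<r}\frac1{\theta p'(z_l)}\Bigr|\le\frac1{2K|p'(z_1)|}.
\]
The term $l=1$ has a real part of modulus at least $1/(K|p'(z_1)|)$. Hence some other term has a real part of the opposite sign. Inversion preserves the sign of the real part.
\end{proof}

\begin{proposition}\label{prop:split}
Let $p$ be regular of degree $m\ge2$. With $O(m\log N)$ essential operations we can compute monic polynomials $f$ and $g$ such that the following holds with probability at least $1-N^{-2}$. The zeros of $p$ fall into two classes $F$ and $G$, with $1\le|F|\le m/2$, and
\begin{enumerate}
\item[(a)] the zeros of $f$ and of $g$ match $F$ and $G$, respectively, one to one within $\tau$;
\item[(b)] every $z_i\in G$ is within $4N^5d_i$ of a point of $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\theta$ uniformly on the unit circle, and let $y=\theta p'$ in $\C[z]/(p)$. The hypothesis of Lemma~\ref{lem:net} fails with probability at most $m/K\le N^{-2}$. Assume that it holds. Let $\epsilon_i=1$ if $\re y_i>0$ and $\epsilon_i=0$ otherwise. This defines two nonempty classes. We call the smaller one $F$, and (b) follows from the lemma.

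Since $2^{-N^2}\le|y_i|\le1$, we may apply Lemma~\ref{lem:comp} $s$ times. The new values have $1/(2K)\le|y_i|\le2K$ and $|\re y_i|\ge|y_i|/K$, with the same signs as before. If $\re y_i>0$, then
\[
1-\Bigl|\frac{y_i-1}{y_i+1}\Bigr|^2\ge\frac{4|y_i|}{K(1+|y_i|)^2}\ge\frac8{9K^2}.
\]
If $\re y_i<0$, the same holds with the fraction inverted. By repeated squaring we form
\[
E=\frac{(y+1)^M}{(y+1)^M+(y-1)^M},\qquad M=N^{10}.
\]
Its values satisfy $|E_i-\epsilon_i|\le\delta:=2^{-N^3}$.

Expanding (\ref{eq:pf}) at infinity yields the sums $\nu_j=\sum_iE_iz_i^j$ for $j\le m$. The integer $d$ nearest to $\re\nu_0$ is $\sum_i\epsilon_i$. Compute the terms of degree at most $d$ of
\[
\exp\Bigl(-\sum_{j\ge1}\nu_jt^j/j\Bigr)=\prod_i(1-z_it)^{E_i}.
\]
For $|t|\le1$ this function differs from $\prod_i(1-z_it)^{\epsilon_i}$ by at most $2^{m+1}m\delta$, and so do its Taylor coefficients. Reversing the computed terms therefore gives a monic polynomial within $2^{m+1}m^2\delta<2^{-2N^2}$ of $\prod_i(z-z_i)^{\epsilon_i}$ on the unit disk. The latter has modulus at least $\tau^d\ge2^{-2N^2}$ on the circle of radius $\tau$ about each of its zeros. Rouch\'e's theorem gives (a) for this class. The other class is obtained from $1-E$.

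We have used $O(\log N)$ operations in the algebra and $O(1)$ operations of type (F1).
\end{proof}

\subsection{Finding roots from landmarks}

Now suppose that we know points near the zeros of $g$, in the weak sense of Proposition~\ref{prop:split}(b). We construct an element of $\C[z]/(g)$ whose values have widely different moduli and apply Lemma~\ref{lem:cf}. In matrix terms, this last step is a single LR step with a shift function of very high degree.

\begin{proposition}\label{prop:finish}
Let $g$ be regular with zeros $x_1,\dots,x_r$. Let $t_1,\dots,t_d$, $1\le d\le N$, be given points such that the distances $D_i=\min_j|x_i-t_j|$ satisfy
\begin{equation}\label{eq:land}
\sigma/2\le D_i\le1,\qquad D_i\le N^6|x_i-x_l|\quad(l\ne i).
\end{equation}
Then $O((r+d)\log N)$ essential operations suffice to compute all $x_i$ within $\tau$, with probability at least $1-1/(2N)$.
\end{proposition}

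\begin{proof}
We measure the relative distance of two nonzero numbers by
\[
\chi(y,y')=\frac{|y-y'|}{|y|+|y'|}.
\]

\emph{Step 1: separate the values.} Choose $\xi_j$ independently and uniformly in the unit disk, and form
\[
y=\sum_{j=1}^d\frac{\xi_j}{z-t_j}\quad\text{in }\C[z]/(g).
\]
Then $|y_i|\le N/D_i$. For any nonzero vector $c$, the event $|\sum_jc_j\xi_j|\le N^{-2}\max_j|c_j|$ has probability at most $N^{-4}$. We apply this to every $y_i$ and every $y_i-y_l$, at a total risk of $N^{-2}$. First we get $|y_i|\ge N^{-2}$, so all moduli lie in $[2^{-N^2},2^{N^2}]$. Next, suppose that $D_i\le D_l$, and let $t_j$ be nearest to $x_i$. The coefficient of $\xi_j$ in $y_i-y_l$ has modulus
\[
\frac{|x_i-x_l|}{D_i|x_l-t_j|}\ge\frac{|x_i-x_l|}{D_i(D_i+|x_i-x_l|)}\ge\frac1{2N^6D_i}.
\]
Since $|y_i|+|y_l|\le2N/D_i$, it follows that $\chi(y_i,y_l)\ge1/(4N^9)\ge N^{-10}$.

\emph{Step 2: compress their range.} For $j=s-1,\dots,0$, choose a new $\theta$ uniformly on the unit circle and replace $y$ by $(\theta y+1/(\theta y))/(2\lambda_j)$. Except with probability $sN/K=sN^{-2}$, Lemma~\ref{lem:comp} applies to every $\theta y_i$ at every step. Then the final moduli lie in $[1/(2K),2K]$.

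We must check that the values stay apart. For $J(y)=y+1/y$ we have
\[
|J(y)-J(y')|=|y-y'|\frac{|yy'-1|}{|yy'|},\qquad
|J(y)|+|J(y')|\le(|y|+|y'|)\frac{|yy'|+1}{|yy'|}.
\]
Also $|re^{i\phi}-1|\ge(r+1)|\sin(\phi/2)|$ for $r\ge0$. Hence each step multiplies $\chi(y_i,y_l)$ by at least $|\sin(\phi/2)|$, where $\phi=\arg(\theta^2y_iy_l)$ is uniform on $[-\pi,\pi]$ given the past. As $|\sin(\phi/2)|\ge|\phi|/\pi$, the mean of $|\sin(\phi/2)|^{-1/2}$ is at most $2$. The product of the $s$ factors is therefore below $N^{-12}$ with probability at most $2^sN^{-6}=N^{-4}$. At a total risk of $N^{-2}$, all pairs end with $\chi(y_i,y_l)\ge N^{-22}$, and so with $|y_i-y_l|\ge N^{-25}$.

\emph{Step 3: separate their moduli.} Put $w=y+\zeta$ with $\zeta$ uniform in the unit disk. Then
\[
|w_i|^2-|w_l|^2=|y_i|^2-|y_l|^2+2\re\bigl(\bar\zeta(y_i-y_l)\bigr)
\]
has density at most $1/(\pi|y_i-y_l|)$. At a total risk of $N^{-2}$, all these differences exceed $N^{-29}$ in modulus. Almost surely no $w_i$ is zero. Number the zeros so that $|w_1|>\dots>|w_r|$. Since $|w_i|\le3N^3$, we have $|w_{i+1}/w_i|^2\le1-N^{-36}$. Repeated squaring now gives $W=w^{N^{41}}$, with $|W_{i+1}/W_i|\le2^{-N^4}$.

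\emph{Step 4: read off the roots.} Run the Euclidean algorithm on $g$ and $h=Wg'\bmod g$. In Lemma~\ref{lem:cf}, each product of squared differences has modulus between $2^{-N^3}$ and $1$. For each $k$, the numbers $|c_S|$ with $|S|=k$ and $S\ne\{1,\dots,k\}$ therefore add up to at most $\kappa|c_{\{1,\dots,k\}}|$, where $\kappa=2^{N+N^3-N^4}$. Hence $H_k\ne0$ and $|A_k-(x_1+\dots+x_k)|\le2N\kappa$. The zero of the $k$th quotient is within $4N\kappa\le\tau$ of $x_k$.

The failure probability is at most $(s+3)N^{-2}\le1/(2N)$. We have used $O(\log N)$ operations in the algebra and $O(1)$ operations of type (F2).
\end{proof}

\subsection{The complete algorithm}

A polynomial of degree one is solved exactly. Otherwise we split $p$ by Proposition~\ref{prop:split} and find the zeros of $f$ recursively. We then use them as the points $t_j$ in Proposition~\ref{prop:finish} to find the zeros of $g$.

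\begin{proposition}\label{prop:rec}
Let $q$ be monic of degree $n\le N$, with zeros that lie in $|z|\le1/4$ and are at least $2\sigma$ apart. With probability at least $3/4$ the procedure finds all zeros of $q$ within $\sigma$. It uses $O(n\log N)$ essential operations and $O(n\log n\log N)$ operations in total.
\end{proposition}

\begin{proof}
The degree at least halves in each call, so the costs form a geometric series. There are at most $\log N$ levels, and each fails with probability at most $1/N$ if no failure has occurred before. Assume that none fails. The zeros of a polynomial at depth $j$ are within $j\tau$ of distinct zeros of $q$, so all polynomials that occur are regular.

We show by induction that a call of degree $m$ has error at most $m\tau$. The points $t_j$ are then within $N\tau$ of the class $F$. Let $x_i$ be the zero of $g$ that matches $z_i\in G$. Then $D_i\le1$ and $D_i\ge\sigma-(N+1)\tau\ge\sigma/2$. For $l\ne i$,
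\[
D_i\le4N^5d_i+(N+1)\tau\le5N^5d_i\le10N^5|x_i-x_l| .
\]
Thus (\ref{eq:land}) holds. The error is at most $\max\{m\tau/2+\tau,2\tau\}\le m\tau$. Finally, $n\tau\le\sigma$.
\end{proof}

It remains to reduce the general case to this one.

\begin{theorem}\label{thm:upper}
Let $n,b\ge2$. For every nonzero $p$ of degree at most $n$, numbers $\gamma,\hat z_1,\dots,\hat z_n$ satisfying {\rm(\ref{eq:be})} can be computed with an expected number of $O(n\log(nb))$ essential operations and $O(n\log n\log(nb))$ operations in total.
\end{theorem}

\begin{proof}
Divide $p$ by a coefficient of largest modulus, and put $\delta=2^{-b}/(4n+4)$. If $|a_n|<\delta$, replace $a_n$ by $\delta$. Add $\delta\zeta$ to $a_0$, with $\zeta$ uniform in the unit disk. The result $p_1$ satisfies $\norm{p-p_1}\le3\delta$. Let $\gamma$ be its leading coefficient and $R=12/\delta$. By Cauchy's bound, the zeros $z_i$ of
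\[
q(z)=p_1(Rz)/(\gamma R^n)
\]
lie in $|z|\le1/4$.

With probability at least $1-1/(4n)\ge7/8$, all $n-1$ critical values of $p_1$ have modulus at least $\delta/(2n)$. In that case
\[
\min_{i\ne l}|z_i-z_l|\ge\prod_{i\ne l}|z_i-z_l|=n^n\prod_{q'(c)=0}|q(c)|\ge\Bigl(\frac{\delta}{2nR^n}\Bigr)^{n-1}.
\]
Let $N$ be the least power of two above $Cn^2(b+\log n)$, for a large absolute constant $C$. Then Proposition~\ref{prop:rec} applies to $q$. Multiplying its output by $R$ gives the zeros of $p_1$ within $R2^{-N}$. By Lemma~\ref{lem:fb}, the resulting $\hat p=\gamma\prod_i(z-\hat z_i)$ satisfies $\norm{\hat p-p_1}\le\delta$.

Multiply out $\hat p$, and accept if every coefficient of $p-\hat p$ has modulus at most $4\delta$. Otherwise start again. An accepted answer satisfies (\ref{eq:be}), and each trial is accepted with probability greater than $1/2$. Since $\log N=O(\log(nb))$, the bounds follow.
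\end{proof}

\subsection{Low precision}

When $b$ is much smaller than $n$, we apply Theorem~\ref{thm:upper} to local Taylor polynomials of degree $O(b)$.

\begin{theorem}\label{thm:low}
If $n,b\ge2$ and $b\ge\log n$, then $L(n,b)=O(n\log b)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:upper} we may assume that $b\le n$. Normalize $p$ as before. Put $\delta=2^{-b}/4$ and
\[
q=p+\delta(\zeta_0+\zeta_1z^n),\qquad q^*(z)=z^nq(1/z),
\]
with $\zeta_0,\zeta_1$ independent and uniform in the unit disk. We look for the zeros of $q$ and of $q^*$ in the unit disk. We describe the procedure for $q$.

Start with the square $[-1,1]^2$. Subdivide into four any square that meets the closed unit disk and whose circumscribed disk, with center $c$ and radius $r$, has $|c|+4r>1+b/n$. A subdivided square has $5r>b/n$ and its center within $4r$ of the unit circle, so there are $O(1/r)$ of each size. We end with $O(n/b)$ squares, each with $r\ge1/(10n)$. Their intersections with the unit disk are the \emph{cells}.

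Set
\[
B=(n+2)e^b,\quad\beta=\frac{\delta}{160n},\quad t_0=2^{-C_1b},\quad\ell=C_2b,\quad\nu=3B2^{-\ell}.
\]
Here $C_1$ is a large integer constant and $C_2$ is a much larger one. Since $n$, $B$, and $1/\beta$ are all $2^{O(b)}$, this choice ensures the inequalities used below.

For a cell, let $G(t)=q(c+rt)$. Then $|G|\le B$ on $|t|\le4$. The Taylor polynomial of degree $\ell$ of $G$ has norm at most $2B$ and depends linearly on $q$, so it costs no essential operations. Apply Theorem~\ref{thm:upper} to it with precision $2\ell$; if it vanishes, skip the cell. We obtain a factored polynomial $\hat G$ with $|\hat G-G|\le\nu$ on $|t|\le2$. On $|t|\le1$ we then have $|\hat G'-G'|\le\nu$ and $|\hat G''|\le4B$.

For each zero $t$ of $\hat G$, keep the point $c+rt$ if it lies in the cell at distance more than $t_0$ from the boundary and $|\hat G'(t)|\ge\beta$. The expected cost is $O(b\log b)$ per cell and $O(n\log b)$ in all. Accept if $q$ and $q^*$ together yield $n$ points. Otherwise start again.

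\emph{An accepted answer is correct.} A polynomial $G$ of degree at most $n$ has a zero within $n|G(t)/G'(t)|$ of $t$. So each kept point is within $2n\nu/\beta\le t_0$ of a zero of $q$ in the interior of its cell. Two points kept from one cell are at least $r\beta/(2B)>2t_0$ apart, by the bound on $\hat G''$. Hence the $n$ points approximate distinct zeros $z_i$ of $q$ and $w_j$ of $q^*$ in the open unit disk, and
\[
q=\gamma\prod_i(z-z_i)\prod_j(1-w_jz).
\]
We return the approximations to the $z_i$ and the reciprocals of those to the $w_j$, first replacing $0$ by $t_0$ if necessary. Lemma~\ref{lem:fb} with $t=2t_0$, and $\norm{p-q}\le2\delta$, give (\ref{eq:be}).

\emph{A trial is accepted with probability at least $3/4$.} Let $Z$ consist of the points of the closed unit disk where $|q'|<\delta/4$ or that lie within $2t_0$ of a cell boundary. This set does not depend on $\zeta_0$. Given $\zeta_1$, the area formula bounds the probability that $q$ has a zero in $Z$ by
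\[
\frac1{\pi\delta^2}\int_Z|q'|^2\le\frac1{16}+O(n^5t_0/\delta^2)\le\frac18 .
\]
Suppose there is no such zero, and let $c+rt$ be a zero of $q$ in a cell. Then $|G'(t)|\ge4\beta$, so $|\hat G'(t)|\ge3\beta$, while $|\hat G(t)|\le\nu$. Thus $\hat G$ has a zero within $\ell\nu/(3\beta)\le t_0$ of $t$, and this zero passes both tests. The same argument applies to $q^*$, with $\zeta_0$ and $\zeta_1$ exchanged.
\end{proof}

\section{The lower bound}\label{sec:lower}

The idea is that the outputs of a cheap algorithm satisfy an algebraic relation of low degree with the inputs. True roots cannot come close to satisfying such a relation, because analytic continuation permutes them in too many ways.

We use four published results.
\begin{enumerate}
\item[(R1)] (Strassen \cite{Str73}; see \cite[Chap.~8]{BCS}.) If a rational map of $d$ variables is computed with $T$ essential operations, then the closure of its graph is an irreducible variety of dimension $d$ and degree at most $2^T$.
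\item[(R2)] (Chardin \cite{Cha}.) On an irreducible variety of dimension $d$ and degree $\Delta$, the polynomials of degree at most $D$ span a space of dimension at most $\Delta\binom{D+d}{d}$.
\item[(R3)] (Ben-Or \cite{BO}.) A subset of $\R^v$ defined by equations and $h$ inequalities, all of degree at most two, has at most $3^{v+h}$ connected components.
\item[(R4)] (Brudnyi and Ganzburg \cite{BG}.) If $E$ is a subset of positive measure of a convex body $V\subset\R^k$ and $Q$ has degree at most $d$, then $\sup_V|Q|\le(4k|V|/|E|)^d\sup_E|Q|$. The complex-valued case follows by taking the real part of a suitable multiple of $Q$.
\end{enumerate}

\subsection{A family of hard polynomials}

Fix $2\le k\le n$, and put $m=\lfloor n/k\rfloor$, $n'=mk$, and $\kappa=nk^k$. All constants implied by $O(\cdot)$ in this section are absolute. Let
\[
I=\prod_{i=1}^k\bigl(i-\tfrac14,\,i+\tfrac14\bigr)\subset\R^k,
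\]
and let $c(u)=(c_1,\dots,c_k)$ be defined by $\prod_i(y-u_i)=y^k+c_1y^{k-1}+\dots+c_k$. The map $c$ is injective on $I$. Its image is the open set on which this polynomial has prescribed signs at the points $i\pm\frac14$, so $c(I)$ is described by $2k$ linear inequalities.

For $u=(u_1,\dots,u_m)\in I^m$, where now $u_j=(u_{j1},\dots,u_{jk})$, write $a_j=c(u_j)$ and $a=(a_1,\dots,a_m)=c(u)$. Let $\omega_1,\dots,\omega_m$ be the $m$th roots of unity, and let $A_i$ be the polynomial of degree less than $m$ with $A_i(\omega_j)=a_{ji}$. For a small $\rho>0$ put
\[
p_a(z)=z^{n-n'}\Bigl[(z^m-1)^k+\sum_{i=1}^k\rho^iA_i(z)(z^m-1)^{k-i}\Bigr].
\]
This polynomial is monic of degree $n$. Its coefficients are affine functions of $a$, so it can be formed from $a$ with no essential operations. Near $\omega_j$ we use the \emph{local coordinate} $y$ defined by $z=\omega_j(1+\rho y/m)$.

\begin{lemma}\label{lem:family}
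There is an absolute constant $C_1$ with the following property. Let $0<\eta\le1/4$, $\rho=\eta\kappa^{-C_1}$, and $2^{-b}\le\rho^{k+1}$. Suppose that $\hat z_1,\dots,\hat z_n$ satisfy {\rm(\ref{eq:be})} for $p_a$. Then $n-n'$ of them lie in $|z|<1/2$, and for each $(j,i)$ exactly one has its local coordinate at $\omega_j$ within $\eta/4$ of $u_{ji}$.
\end{lemma}

\begin{proof}
The inverse Fourier transform gives $\norm{A_i}\le m(k+2)^k$, and hence $\norm{p_a}\le\kappa^{O(1)}$. Let $\hat p=\gamma\prod_i(z-\hat z_i)$. For $|y|\le k+1$ we have $|z|^n\le2$ and
\[
z^m-1=\rho\bigl(y+O(\rho k^2)\bigr),\qquad A_i(z)=a_{ji}+O(\rho\kappa^{O(1)}).
\]
Since $2^{-b}\le\rho^{k+1}$, it follows that
\[
\hat p(z)=\omega_j^{n-n'}\rho^k\Bigl[\prod_i(y-u_{ji})+O(\rho\kappa^{O(1)})\Bigr].
\]
On the circle $|y-u_{ji}|=\eta/4$ the product has modulus at least $\eta4^{-k}\ge\eta\kappa^{-2}$. On $|z|=1/2$, the polynomial $\hat p$ differs by $O(\rho\kappa^{O(1)})$ from $z^{n-n'}(z^m-1)^k$, which has modulus at least $4^{-k}$. For large $C_1$, Rouch\'e's theorem applies on all of these circles.
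\end{proof}

\subsection{Roots stay away from relations of low degree}

Let $\mathcal P$ be the space of complex polynomials $P(a,y)$ that have degree less than $k$ in each $a_{ji}$ and at most $k-i$ in each $y_{ji}$. Its dimension is $k^{n'}(k!)^m$. In this subsection, distances between vectors are measured in the maximum norm.

\begin{lemma}\label{lem:avoid}
There is an absolute constant $C_2$ such that the following holds with $\eta=\kappa^{-C_2k^3}$. Let $P\in\mathcal P$ be nonzero, and let $u$ be uniform in $I^m$. With probability at least $3/4$, we have $P(c(u),y)\ne0$ for all $y$ within $\eta/4$ of $u$.
\end{lemma}

\begin{proof}
First consider a polynomial $P$ in a single block of variables, with the same degree bounds. Then $Q(u)=P(c(u),u)$ has degree at most $k^3$. Let $|Q|_*$ be its maximum modulus on $[0,k+1]^k$.

Fix $u\in I$. Because $c$ is symmetric, the values of $P(c(u),\cdot)$ at all permutations of $u$ are values of $Q$. They determine the coefficients of $P(c(u),\cdot)$. Indeed, once $y_1,\dots,y_{i-1}$ have been assigned distinct entries of $u$, there remain $k-i+1$ entries available for $y_i$, and the degree in $y_i$ is at most $k-i$. So we can interpolate successively in $y_k,y_{k-1},\dots,y_1$. The nodes lie in $[0,k+1]$ and are at least $1/2$ apart, so each stage amplifies bounds by at most $k^{O(k)}$. The coefficients are therefore at most $k^{O(k^2)}|Q|_*$ in modulus. Consequently
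\begin{equation}\label{eq:lip}
|P(c(u),y)-Q(u)|\le\eta\,k^{O(k^2)}|Q|_*\qquad\text{for complex $y$ within $\eta$ of $u$.}
\end{equation}
On the other hand, the cube $[0,k+1]^k$ has $(2k+2)^k$ times the volume of $I$. By (R4), for $u$ uniform in $I$,
\begin{equation}\label{eq:remez}
|Q(u)|\ge\kappa^{-O(k^3)}|Q|_*\qquad\text{with probability at least }1-\frac1{4m}.
\end{equation}

Now return to $m$ blocks. If $P(c(u),u)$ were the zero polynomial, interpolation in one block after another would show that $P(a,\cdot)=0$ for all $a$ in the open set $c(I)^m$. Thus $M_0=|P(c(u),u)|$ is almost surely positive. Let $M_j$ be the maximum of $|P(c(u),y)|$ over complex $y$ such that $y_l$ is within $\eta$ of $u_l$ for $l\le j$, and $y_l=u_l$ for $l>j$.

Condition on all blocks of $u$ other than $u_j$. Each admissible choice $t$ of $(y_1,\dots,y_{j-1})$ leaves a polynomial $P_t$ in block $j$, with a corresponding $Q_t$. The set of choices is compact and does not depend on $u_j$. Put $S=\max_t|Q_t|_*$. By (\ref{eq:lip}),
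\[
M_j\le M_{j-1}+\eta\,k^{O(k^2)}S .
\]
Apply (\ref{eq:remez}) to a $Q_t$ that attains $S$. With probability at least $1-1/(4m)$,
\[
M_{j-1}=\max_t|Q_t(u_j)|\ge\kappa^{-O(k^3)}S .
\]
For large $C_2$ these two bounds give $M_j\le(1+1/(2m))M_{j-1}$. Hence $M_m\le2M_0$ with probability at least $3/4$.

In that case let $y$ be within $\eta/4$ of $u$. The function
\[
\phi(x)=P\bigl(c(u),u+4x(y-u)\bigr)-P(c(u),u)
\]
vanishes at $0$ and is bounded by $3M_0$ on $|x|\le1$. By the Schwarz lemma, $|\phi(1/4)|\le3M_0/4<M_0$. Therefore $P(c(u),y)\ne0$.
\end{proof}

\subsection{Counting}

\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,C_0>0$ such that, for $n,b\ge2$ and $b\ge\frac12\log^2n$,
\[
L(n,b)\ge c_0\,n\log\min\{n,b\}-C_0\,n .
\]
\end{theorem}

\begin{proof}
We may assume that $\min\{n,b\}$ exceeds a large constant. Put $k=\lfloor\min\{n,b\}^{1/10}\rfloor$, and take $\eta$ and $\rho$ from Lemmas~\ref{lem:avoid} and \ref{lem:family}. Then
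\[
\log(1/\rho^{k+1})=O\bigl(k^4(\log n+k\log k)\bigr)=O(b^{9/10}),
\]
so $2^{-b}\le\rho^{k+1}$, as required.

Take an algorithm of expected cost $L$, and stop it when it is about to exceed $T=2L$ essential operations. It still answers with probability at least $1/2$ on each input. Run it on $p_a$, with $u$ uniform in $I^m$. By averaging, we can fix its random choices so that it answers for a set of $u$ of probability at least $1/2$. We now have a deterministic tree with input $a$ that is correct whenever it answers. At most $2^T$ of its leaves give answers.

Consider the inputs $a\in c(I)^m$ that reach one such leaf. Introduce a variable and a quadratic equation for each essential multiplication or division on the path. There is an inequality for each comparison and for each nonzero divisor, and there are $2n'$ inequalities for $c(I)^m$. By (R3), the resulting set has at most $3^{3n'+2T}$ connected components.

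On each component the outputs are continuous. By Lemma~\ref{lem:family}, they lie in a fixed family of disjoint closed disks: the disk $|z|\le1/2$, and the disks $|y-i|\le1/3$ in the local coordinate at each $\omega_j$. So the index of the output that approximates $u_{ji}$ is constant on the component. Let $\hat y_{ji}$ be the real part of the local coordinate of that output. Then $a\mapsto\hat y(a)$ is a rational map computed with at most $T$ essential operations, and $\hat y(a)$ is within $\eta/4$ of $u$.

By (R1), for all inputs that are answered, the points $(a,\hat y(a))$ lie on a union $\Gamma$ of irreducible varieties of dimension $n'$. Their degrees add up to at most
\[
2^T\cdot3^{3n'+2T}\cdot2^T=36^T\,27^{n'}.
\]
The members of $\mathcal P$ have total degree at most $2(k-1)n'$. By (R2), their restrictions to $\Gamma$ span a space of dimension at most
\[
36^T\,27^{n'}\binom{2kn'}{n'}\le36^T(54ek)^{n'}.
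\]
But $\dim\mathcal P\ge(k^2/e)^{n'}$ and $54e^2<400$. If $36^T<(k/400)^{n'}$, then some nonzero $P\in\mathcal P$ vanishes on $\Gamma$. With probability at least $1/2$, $P(c(u),\cdot)$ then has a zero within $\eta/4$ of $u$. This contradicts Lemma~\ref{lem:avoid}. Therefore
\[
2L\log36\ge n'\log(k/400),
\]
and $n'\ge n/2$ completes the proof.
\end{proof}

Theorems~\ref{thm:low} and \ref{thm:lower} together give our main result.

\begin{theorem}\label{thm:main}
Fix $C\ge1$. As $n\to\infty$, we have $L(n,b)=\Theta(n\log b)$ uniformly for $\log^2n\le b\le n^C$.
\end{theorem}

So far we have considered the backward error. The results carry over to the forward error.

\begin{corollary}
The zeros of a monic polynomial of degree $n$, all lying in $|z|\le2$, can be computed within $2^{-b}$, with their multiplicities, by an expected number of $O(n\log n\log(nb))$ operations. For $b=n^{\Theta(1)}$, the number of essential operations needed for this task is $\Theta(n\log n)$.
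\end{corollary}

\begin{proof}
Put $t=2^{-b}/(2n)$. Apply Theorem~\ref{thm:upper} with a precision $b'=O(n(b+\log n))$ such that $2^{-b'}9^n<t^n$. On the boundary of the union of the disks of radius $t$ about the zeros, $|p|\ge t^n>|p-\hat p|$. So $p$ and $\hat p$ have equally many zeros in each component of this union, and each component has diameter at most $2^{-b}$.

Conversely, by Lemma~\ref{lem:fb}, a forward error of $2^{-b}$ gives a backward error of at most $2n^22^{-b}\le2^{-b/2}$ for large $n$. The zeros of the polynomials $p_a$ lie in $|z|\le2$ by Lemma~\ref{lem:family}, so the proof of Theorem~\ref{thm:lower} applies.
\end{proof}

\section{Conclusions}

Computing all roots of a polynomial with backward error $2^{-b}$ takes $\Theta(n\log b)$ essential operations, at every precision from $\log^2n$ to any fixed power of $n$. Multiple roots and nested clusters do not make the problem harder in this measure, since a single sign computation splits all clusters at once.

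Several questions remain. When linear operations are counted too and $b=n^{\Theta(1)}$, our bounds are $\Omega(n\log n)$ and $O(n\log^2n)$; the same gap is open for multiplying out linear factors. When $b$ grows faster than every power of $n$, we do not know whether $O(n\log b)$ is optimal. We also do not know whether the randomization can be removed, or whether the splitting of Lemma~\ref{lem:net} leads to a method that is stable in floating-point arithmetic.

\end{document}
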